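# Final states of axially symmetric relativistic membranes, and the catenoid threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the long-time behaviour of axially symmetric timelike minimal hypersurfaces in $\mathbb R^{1+3}$ with two catenoidal ends, for finite-energy data of arbitrary size. Every solution either pinches in finite time, converges locally to the catenoid, or has a neck that expands at asymptotically the speed of light. We also prove the threshold picture conjectured by Donninger, Krieger, Szeftel and Wong. On one side of their stable manifold the membrane pinches. On the other side it stays smooth forever and expands.

## 1. Introduction

### 1.1. Previous results

The catenoid is an unstable static solution of the hyperbolic vanishing mean curvature equation. Following Krieger and Lindblad [KL], Donninger, Krieger, Szeftel and Wong [DKSW] constructed a codimension one manifold of small perturbations in $\mathbb R^{1+3}$ that converge back to it, under axial and mirror symmetry. Codimension one stability without symmetry is now known for the $n$-dimensional catenoid when $n\ge5$ (Lührmann, Oh and Shahshahani [LOS]), $n=4$ (Tang [T]) and $n=3$ (Oh and Shahshahani [OS]).

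All these results concern solutions that stay near the catenoid. On numerical evidence, [DKSW, §2.4] suggested that their manifold separates collapse of the neck from accelerated widening, and posed this as an open problem.

For large data there are singularity theorems for closed strings [NT], for closed axially symmetric membranes [W] and for certain radial graphs [CL]. There is also global existence for short pulses on a plane [WW]. I know of no classification of final states for membranes. For semilinear wave equations the corresponding results are soliton resolution [DKM] and the threshold theory of [NS].

### 1.2. Setting

Write the profile curve of a moving surface of revolution as $X(t,s)=r+iz$, with $r>0$ and $s\in\mathbb R$. We use the orthonormal gauge [H, W]:
$$X_t\perp X_s,\qquad |X_t|^2+r^2|X_s|^2=1.$$
Thus $2\pi\,ds$ is the energy element. With $L=\partial_t+r\partial_s$ and $\underline L=\partial_t-r\partial_s$, the gauge conditions and the equation of motion become
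$$LX=e^{i\alpha},\qquad \underline LX=-e^{i\beta},\tag{1.1}$$
$$\underline L\alpha=-L\beta=\frac{\sin\alpha+\sin\beta}{2r}.\tag{1.2}$$

A solution is *classical*, that is, a timelike minimal immersion, exactly where $\alpha-\beta\not\equiv\pi \pmod{2\pi}$. The system continues smoothly through the lightlike cusps where this fails, as observed in [W]. We always work with this continuation. Our results therefore apply in particular to all global classical solutions.

The catenoid $X_c$ is $r=\cosh z$, with $s=0$ at the neck and $\alpha=\beta=\theta_c$. On its upper half, $\theta_c=\gamma(r):=\arcsin(1/r)$. The mirror symmetry is
$$(s,z,\alpha,\beta)\mapsto(-s,-z,\pi-\beta,\pi-\alpha).$$

Smooth data have **finite energy** if $r\to\infty$ as $|s|\to\infty$, and both the data and their mirror image satisfy
$$\int^{+\infty}\big(|e^{i\alpha}-e^{i\gamma(r)}|^2+|e^{i\beta}-e^{i\gamma(r)}|^2\big)\,ds<\infty .$$
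Every compactly supported perturbation of the catenoid qualifies, however large. For $r\geq1$ put
$$W(r)=\int_1^r\sqrt{x^2-1}\,dx,\qquad \sigma^\pm=s-z\mp W(r),\qquad \mathcal E=\sigma^+|_{s=+\infty}-\sigma^-|_{s=-\infty}.$$
The quantity $\mathcal E$ is finite and conserved (§2). For compactly supported perturbations, $2\pi\mathcal E$ is the energy minus that of the catenoid.

Let $[0,T)$ be the maximal interval of existence, and let $\rho(t)=\min_s r(t,s)$ be the neck radius.

### 1.3. Results

**Theorem 1 (final states).** *Every finite-energy solution does exactly one of the following.*

* **(P) Pinching.** *$T<\infty$ and $\rho(t)\to0$ as $t\to T$.*
* **(C) Convergence to the catenoid.** *$T=\infty$ and $\rho(t)\to1$. If $s(t)$ is any minimum point of $r(t,\cdot)$, then*
$$X(t,s(t)+\cdot)-iz(t,s(t))\to X_c\ \text{ in }H^1_{\rm loc},\qquad X_t(t,s(t)+\cdot)\to0\ \text{ in }L^2_{\rm loc}.$$
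*For each $K$, the set $\{s:r(t,s)\le K\}$ has diameter bounded uniformly in $t$.*
* **(E) Expansion at the speed of light.** *$T=\infty$ and $\rho(t)=t-t_*+o(1)$ for some $t_*\in\mathbb R$.*

No smallness, mirror symmetry or a priori bound is assumed.

**Theorem 2 (below the energy of the catenoid).** *Suppose $\mathcal E<0$. Then $\rho(0)\ne1$. If $\rho(0)<1$ then (P) holds, and if $\rho(0)>1$ then (E) holds.*

This is an analogue of the Payne–Sattinger dichotomy [PS].

Now let $y$ be arclength on the catenoid, so that $r_c=\sqrt{1+y^2}$. As in [DKSW], describe nearby mirror symmetric surfaces by their outward normal displacement $\phi(t,y)$, which is even in $y$. The Jacobi operator $-r_c^{-1}\partial_yr_c\partial_y-2r_c^{-4}$ has a negative eigenvalue $-k^2$ with a positive even eigenfunction $Y$ [DKSW, §2.2]. We normalize $Y$ in $L^2(r_c\,dy)$. Put
$$\|(\phi_0,\phi_1)\|_*=\sup_y\big[|\phi_0|+r_c^2(|\phi_0'|+|\phi_0''|+|\phi_1|+|\phi_1'|)\big].$$

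**Theorem 3 (threshold).** *There are $\delta_0,\delta_1>0$ and a Lipschitz function $\lambda_*(\phi_0,\phi_1)\in(-\delta_0,\delta_0)$, defined on smooth even pairs with $\|(\phi_0,\phi_1)\|_*\le\delta_1$, with the following property. For $|\lambda|\le\delta_0$, the solution with $(\phi,\phi_t)|_{t=0}=(\phi_0+\lambda Y,\phi_1)$*

1. *satisfies (P) if $\lambda<\lambda_*$;*
2. *is classical for all $t\ge0$ and satisfies (C) if $\lambda=\lambda_*$;*
3. *is classical for all $t\ge0$ and satisfies (E) if $\lambda>\lambda_*$.*

The solutions of [DKSW] satisfy neither (P) nor (E). For data covered by both theorems, their manifold is therefore $\{\lambda=\lambda_*\}$, and it separates two open regimes.

The scope has three limits. Axial symmetry is used throughout. The convergence in (C) is local and has no rate. In (P) the classical solution breaks down by time $T$, but we do not decide whether a cusp precedes the pinch.

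### 1.4. Outline

Section 3 proves a universal Hölder bound for solutions that do not pinch. It bounds the radiated energy unless $\rho\to\infty$. Section 4 finds an exact linear system for the square roots of the null energy densities, and deduces decay in the far region from a maximum principle. Section 5 carries this decay to the neck by sideways energy estimates. The guiding principle, that a solution which does not radiate is static, is that of [DKM].

Section 6 treats $\rho\to\infty$ by two virial identities. Sections 7 and 8 prove Theorem 3 by a standard invariant cone argument and a new nonlinear invariant region.

## 2. Basic identities

The induced metric is $\cos^2\frac{\alpha-\beta}2\,(-dt^2+r^{-2}ds^2)+r^2d\vartheta^2$. With $\Box=\partial_t^2-\partial_sr^2\partial_s$, the minimal surface equation reads
$$\Box z=0,\qquad \Box r=-\frac{1+\cos(\alpha-\beta)}{2r}.\tag{2.1}$$
Given (1.1), this is equivalent to (1.2), because $\underline LLX=\Box X+X_s\cos\alpha$ and $L\underline LX=\Box X+X_s\cos\beta$. We constantly use
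$$|X_t|\le1,\qquad r|X_s|\le1 .\tag{2.2}$$
In particular, $\rho$ is 1-Lipschitz.

To construct solutions, solve the hyperbolic system formed by (1.2) and $2X_t=e^{i\alpha}-e^{i\beta}$. Differentiation shows that $X_s-(e^{i\alpha}+e^{i\beta})/2r$ is independent of $t$, so (1.1) propagates. While $r$ stays away from zero, (2.2) shows that $(\alpha_s,\beta_s)$ solves a linear transport system with locally bounded coefficients. Smoothness therefore persists. The characteristic speeds are $O(1+t+|s|^{1/2})$, so domains of dependence are compact. Hence $T<\infty$ only in case (P).

Write $p=\cos\alpha$ and $q=\cos\beta$, so that $2r_t=p-q$ and $2rr_s=p+q$. For any function $m(r)$, (2.1) gives
$$\partial_t(mr_t)-\partial_s(mr^2r_s)=-m'pq-\frac m{2r}\big(1+pq+\sin\alpha\sin\beta\big).\tag{2.3}$$

**Null coordinates.** Let $Lu=\underline Lv=0$, with $v=-u=s$ at $t=0$. Set $a=1/\underline Lu>0$ and $b=1/Lv>0$. From $[\underline L,L]=(r_t/r)(L-\underline L)$ we get
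$$du=\frac{dt-ds/r}{2a},\qquad dv=\frac{dt+ds/r}{2b},\qquad L\log a=\underline L\log b=\frac{q-p}{2r}.\tag{2.4}$$

**Energy.** Where $r\ge1$, define
$$f=r\sin\frac{\alpha-\gamma(r)}2,\qquad g=r\sin\frac{\beta-\gamma(r)}2 .$$
Since $1=r\sin\gamma$ and $W'=r\cos\gamma$, we have the calibration identities
$$L\sigma^+=\frac{2f^2}r,\qquad \underline L\sigma^+=-\frac{2g^2}r,\qquad \partial_s\sigma^+=\frac{f^2+g^2}{r^2}.\tag{2.5}$$
So $\sigma^+(0,+\infty)$ is finite. For large $s$, the value $\sigma^+(t,s)$ lies between the values of $\sigma^+$ at the feet of the two backward characteristics. Hence $\sigma^+(t,+\infty)$ is constant. The same holds for $\sigma^-(t,-\infty)$, so $\mathcal E$ is conserved.

Put $e=e_+=\sigma^+(+\infty)-\sigma^+$ and $e_-=\sigma^--\sigma^-(-\infty)$. If $s_-\le s_+$ and $r(t,\cdot)\ge1$ outside $(s_-,s_+)$, then
$$\mathcal E=e_+(s_+)+e_-(s_-)+\sigma^+(s_+)-\sigma^-(s_-),\qquad e_\pm(s_\pm)\ge0.\tag{2.6}$$

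## 3. A universal bound for solutions that do not pinch

**Lemma 3.1.** *There is an absolute constant $C_0$ such that, if $T=\infty$, then*
$$|z(t_0,s_2)-z(t_0,s_1)|^2\le C_0|s_2-s_1|\qquad\text{for all }t_0,s_1,s_2 .$$

*Proof.* Let $H$ be the difference of heights and let $l=s_2-s_1>0$. We may assume $H^2\ge l$. Work in the rectangle $[t_0,t_0+H/4]\times[s_1,s_2]$.

At each time the heights of the endpoints differ by at least $H/2$, so $\min r\le2l/H$ by (2.2). Hence
$$r_{\max}^2\le4l^2/H^2+2l\le6l .$$

Let $\Theta=1+\sin\alpha\sin\beta$. Then $\Theta\ge|\sin\alpha+\sin\beta|=2r|z_s|$, and $p^2,q^2\le2\Theta$. With $m=r^{-1/2}$, the right side of (2.3) equals $-\frac12r^{-3/2}\Theta$.

Fix a nonzero $\chi_0\in C_c^\infty((0,\frac14)\times(-\frac14,\frac14))$. Let $\bar z$ be the mean of the two heights at time $t_0$, and set $\chi=\chi_0\big(\frac{t-t_0}H,\frac{z-\bar z}H\big)$. As a function of $(t,s)$, this vanishes near the boundary of the rectangle. Multiplying (2.3) by $\chi^2$ gives
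$$\tfrac12\iint r^{-3/2}\Theta\chi^2=\iint r^{-1/2}\chi\,(p\,\underline L\chi-q\,L\chi)\le\frac CH\iint r^{-1/2}\Theta^{1/2}|\chi| .$$
By Cauchy–Schwarz, $\iint r^{-3/2}\Theta\chi^2\le Cr_{\max}^{1/2}\,l/H$. The same integral is at least
$$2r_{\max}^{-1/2}\iint\chi^2|z_s|\ge c\,r_{\max}^{-1/2}H^2 .$$
Thus $H^3\le Cr_{\max}l\le Cl^{3/2}$. ∎

**Corollary 3.2.** *Let $T=\infty$, $K\ge1$ and $\rho(t)\le K$. Let $s_-$ and $s_+$ be the first and last points where $r(t,\cdot)=K$. Then*
$$e_+(s_+)+e_-(s_-)+\tfrac12(s_+-s_-)\le C_K:=\mathcal E+2W(K)+\tfrac12C_0 .$$

*Proof.* With $l=s_+-s_-$, we have $\sigma^+(s_+)-\sigma^-(s_-)\ge l-\sqrt{C_0l}-2W(K)$. Insert this in (2.6). ∎

## 4. The far region

### 4.1. Outward rays

The two *outward rays* from a point $P$ are the forward $L$-curve and the backward $\underline L$-curve. Parametrize them by $\ell=|t-t_P|$. Then $r'=p$ on the first and $r'=q$ on the second.

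The triangle inequality for chords of the unit circle gives $1-\cos\alpha\le2(1-\cos(\alpha-\gamma))+2(1-\cos\gamma)$, and likewise for $\beta$. So along either ray, where $r\ge2$,
$$e'\le0,\qquad 0\le1-r'\le\frac{2|e'|}r+\frac2{r^2},\qquad (r^2-4e)'\ge r.\tag{4.1}$$
Adding the last inequality for the two rays gives
$$\partial_s(r^2-4e)\ge1\qquad\text{where }r\ge2.\tag{4.2}$$

Fix $E_0\ge1$, and let $R$ be sufficiently large in terms of $E_0$. Let $\Omega$ be the set of points $(t,s)$ such that
$$r>2\text{ on }\{t\}\times[s,\infty),\qquad e(t,s)\le E_0,\qquad (r^2-4e)(t,s)\ge R^2 .$$
By (4.2), $r\ge R$ on this whole half-line. So $\Omega$ is closed and is stable under increasing $s$. The first defining condition is open, and the other two are preserved by (4.1). Hence outward rays from points of $\Omega$ stay in $\Omega$.

In the rest of this section, constants depend only on $E_0$. On an outward ray from $P\in\Omega$, (4.1) gives first $r\ge r_P/2$, then $r\ge(r_P+\ell)/2$, and finally
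$$0\le r_P+\ell-r\le\int(1-r')\,d\ell\le C/r_P .\tag{4.3}$$
By (2.4), $(\log a)'\le(1-r')/2r$ on the forward ray, and the same holds for $b$ on the backward ray. Thus
$$a\le(1+Cr_P^{-2})\,a_P\ \text{ (forward ray)},\qquad b\le(1+Cr_P^{-2})\,b_P\ \text{ (backward ray)}.\tag{4.4}$$

### 4.2. An exact linear system

Set $\omega=\sqrt{b/r}\,f$ and $\mu=\sqrt{a/r}\,g$, so that $d\sigma^+=2\omega^2dv-2\mu^2du$. Then
$$\underline L\omega=\frac G{2r}\sqrt{\frac br}\;g,\qquad L\mu=-\frac G{2r}\sqrt{\frac ar}\;f,\qquad |G|\le1+\frac3r .\tag{4.5}$$

To verify this, put $A=(\alpha-\gamma)/2$ and $B=(\beta-\gamma)/2$. From $L\log\sqrt{ra}=(p+q)/4r$ and $\gamma'=-\tan\gamma/r$ we obtain
$$L\mu=-\frac{\sqrt{ra}}{2r}\big[\cos(A-B)\sin(\gamma+A)-\tan\gamma\,\cos(\gamma+2A)\cos B\big].$$
The bracket equals $G\sin A$, where
$$G=\cos\gamma\cos(A-B)+\sin\gamma\sin(A+B)+2\sin\gamma\tan\gamma\cos A\cos B .$$
Since $G$ is symmetric in $A$ and $B$, time reversal gives the other equation.

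Let $\omega_0(v)$ be the value of $\omega$ at $t=0$. If $T=\infty$, let $\mu_\infty(u)$ be the limit of $\mu$ along the forward ray. In $\Omega$ define
$$\hat f=f-\sqrt{r/b}\;\omega_0(v),\qquad \hat g=g-\sqrt{r/a}\;\mu_\infty(u).$$

**Proposition 4.1.** *In $\Omega$ we have $|\hat f|\le\sqrt e$. If $T=\infty$, then $\mu_\infty$ exists, and:*

* *(a) $|\hat g|\le\sqrt e$, and $2\int_{-\infty}^{u(P)}\mu_\infty^2\,du\le e(P)$ for every $P\in\Omega$;*
* *(b) $\hat f,\hat g\to0$ uniformly as $t+r\to\infty$ in $\Omega$;*
* *(c) $\int(f^2+g^2)\,dt\to0$ over any sequence of segments $s=\mathrm{const}$ in $\Omega$ of bounded length, on which $r$ is bounded and $t\to\infty$.*

*Proof.* **Step 1: averaging.** Consider the probability density
$$\varpi(\ell)=\tfrac12r_P^{1/2}(r_P+\ell)^{-3/2},\qquad \ell>0.$$
By (4.3)–(4.5),
$$|\hat f(P)|\le\Big(1+\frac C{r_P}\Big)\int_{\rm backward}\varpi|g|\,d\ell,\qquad |\hat g(P)|\le\Big(1+\frac C{r_P}\Big)\int_{\rm forward}\varpi|f|\,d\ell.\tag{4.6}$$

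On either ray let $D(\ell)=e(P)-e\in[0,e(P)]$. Extend $D$ as a constant after the backward ray reaches $t=0$. On that ray $D'=2g^2/r$ and $r\le r_P+\ell$. Integration by parts gives
$$\int_0^\infty\varpi D\,d\ell=\int2(r_P+\ell)\varpi D'\,d\ell\ge4\int\varpi g^2\,d\ell .$$
The same holds with $f$ on the forward ray. In particular $L\mu$ is integrable there, so $\mu_\infty$ exists. We conclude that
$$|\hat f(P)|^2\le\int_{\rm backward}\varpi D\le e(P),\qquad |\hat g(P)|^2\le\int_{\rm forward}\varpi D\le e(P).\tag{4.7}$$

On each time slice after $t_P$ we have $2\int_{-\infty}^{u(P)}\mu^2du\le e(P)$. Fatou's lemma completes (a). Thus $\mu_\infty\in L^2(U)$, where $U=u(\Omega)$ is an interval. Likewise $\omega_0\in L^2(v(\Omega))$.

**Step 2: the data terms.** Let $\xi=t+r$. By (4.3), $\xi\ge\xi_P-1$ on both outward rays. In particular $v(P)\to\infty$ as $\xi_P\to\infty$. Since $\int\varpi^2r\,d\ell\le\frac14$ and $d\ell=b\,dv$,
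$$\int_{\rm forward}\varpi|f-\hat f|\,d\ell\le\tfrac12\|\omega_0\|_{L^2(v\ge v(P))}\to0 .$$

Let $I\subset U$ be compact. The part of $\int_{\rm backward}\varpi|g-\hat g|\,d\ell$ where $u\notin I$ is similarly at most $\frac12\|\mu_\infty\|_{L^2(U\setminus I)}$.

All $L$-curves with $u\in I$ lie in $\Omega$ after a common time. By (4.3) and (4.4), on these curves
$$a\le C_I,\qquad r\ge t-C_I .\tag{4.8}$$
So the part of the backward ray with $u\in I$ has bounded length, and $\varpi^2r\le1/4r\to0$ on it as $\xi_P\to\infty$. Its contribution tends to zero by Cauchy–Schwarz.

Letting $I$ exhaust $U$, we see that (4.6) holds with $\hat g,\hat f$ on the right, up to an error $o(1)$ as $\xi_P\to\infty$.

**Step 3: a maximum principle.** Let $\zeta(r)=1+r^{-1/2}$ and $\Phi=\max(|\hat f|,|\hat g|)/\zeta(r)$. Set $\Phi=0$ beyond the end of a backward ray. For one of the two rays from $P$, Step 2 gives
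$$\Phi(P)\le\int\tilde\varpi\,\Phi\,d\ell+o(1),\qquad \tilde\varpi=\Big(1+\frac{C}{r_P}\Big)\frac{\zeta(r_P+\ell)}{\zeta(r_P)}\,\varpi\ \ge\ \frac\varpi2 .$$
Since $\int\varpi\,\zeta(r_P+\ell)\,d\ell=1+\frac12r_P^{-1/2}$, we have $\int\tilde\varpi\le1$ for $R$ large.

Fix $\delta>0$ and let $N=\limsup_{\xi\to\infty}(\Phi-\delta e)$, which is finite by (4.7). Choose points $P_n$ realizing this limit. On the relevant ray from $P_n$,
$$\Phi\le N+\delta e+o(1)=\Phi(P_n)-\delta D+o(1).$$
Hence $\Phi(P_n)\le\Phi(P_n)-\frac\delta2\int\varpi D+o(1)$, so $\int\varpi D\to0$. By (4.7), $\Phi(P_n)\to0$, and therefore $N\le0$. Thus $\limsup\Phi\le\delta E_0$ for every $\delta>0$, which is (b).

**Step 4.** On a segment $s=\mathrm{const}$, (2.4) gives
$$\int\frac{(f-\hat f)^2+(g-\hat g)^2}r\,dt=2\int\omega_0^2\,dv+2\int\mu_\infty^2\,du .$$
On the segments in (c), $v\to\infty$, and $u$ leaves every compact subset of $U$ by (4.8). So the right side tends to zero, and (c) follows from (b). ∎

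## 5. Convergence to the catenoid

**Proposition 5.1.** *If $T=\infty$, then either (C) holds or $\rho(t)\to\infty$.*

*Proof.* Let $t_n\to\infty$ with $\rho(t_n)\le K$, where $K\ge1$. Take $E_0=C_K+1$ and $R\ge K$. Let $s_n$ be the last point where $r(t_n,\cdot)=2R$. By Corollary 3.2, at $(t_n,s_n)$ we have $e\le E_0-1$ and $r^2-4e\ge3R^2$.

Fix $\Lambda\ge4$. Consider the largest segment of $\{s=s_n,\ |t-t_n|\le\Lambda\}$ that contains $(t_n,s_n)$ and lies in $\Omega$. On it $|X_t|\le(|f|+|g|)/r$. By Proposition 4.1(c), $X$ varies by $o(1)$ on the segment, and hence so does $e$. So for large $n$ its endpoints are interior to $\Omega$, and it is the whole segment $|t-t_n|\le\Lambda$.

Translate $t$, $s$ and $z$ so that $(t_n,s_n)$ becomes $(0,\bar s)$, where $\bar s>0$ and $X(0,\bar s)=X_c(\bar s)$. Put
$$d_1=|e^{i\alpha}-e^{i\theta_c(s)}|^2,\qquad d_2=|e^{i\beta}-e^{i\theta_c(s)}|^2,\qquad F=d_1+d_2+|X-X_c(s)|^2 .$$
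We have shown that $\int_{-\Lambda}^\Lambda F(t,\bar s)\,dt\to0$.

Subtract from (1.2) the static equation $\partial_s\theta_c=-\sin\theta_c/r_c^2$. On bounded sets where $r\ge\frac12$, this shows that $\underline Ld_1$ and $Ld_2$ are $O(F)$. So are the first derivatives of $|X-X_c|^2$. By (2.2) it follows that
$$\Big|\partial_sF-\partial_t\frac{d_1-d_2}r\Big|\le CF,\qquad \big|\partial_tF-\partial_s\big(r(d_1-d_2)\big)\big|\le CF.\tag{5.1}$$

Use the first inequality, with $s$ as the evolution variable, on the region
$$|s-\bar s|\le\Lambda/4,\qquad |t|\le\Lambda-2|s-\bar s| .$$
As long as $r\ge\frac12$, the lateral boundary terms have the good sign, and Gronwall's inequality gives $\int F(t,s)\,dt=o(1)$. Since $X$ is 1-Lipschitz in $t$, this forces $X-X_c=o(1)$ uniformly, and so $r\ge\frac34$. By continuity in $s$, the estimate holds on the whole region.

Since $\Lambda$ is arbitrary, $X\to X_c$ locally uniformly and $F\to0$ in $L^1_{\rm loc}(\mathbb R^2)$. Testing the second inequality in (5.1) against a cutoff on $t\ge0$ gives $F(0,\cdot)\to0$ in $L^1_{\rm loc}(\mathbb R)$.

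By Corollary 3.2, the sublevel sets of $r(t_n,\cdot)$ have bounded diameter. So the minimum points converge to the neck of this catenoid. Thus $\rho(t_n)\to1$, and the convergence in (C) holds along $t_n$.

This applies to every sequence $t_n\to\infty$ on which $\rho$ is bounded. Since $\rho$ is continuous, either $\rho\to\infty$, or $\rho\to1$ and (C) holds. ∎

## 6. Expansion at the speed of light

Throughout this section, $T=\infty$ and $\rho\to\infty$.

### 6.1. Linear growth

**Lemma 6.1.** *There is an absolute constant $C_*$ with the following property. Let $0<\epsilon<1$, let $M$ be large depending on $\epsilon$ and $\mathcal E$, and suppose $\epsilon M\le\rho\le M$ on $[t_1,t_2]$. Then*
$$\int_{t_1}^{t_2}\rho^2\,dt\le C_*M\big(\rho(t_1)^2+\rho(t_2)^2\big).$$

*Proof.* **Step 1: a lower bound at the neck.** Let $r(t_0,s_0)=\rho(t_0)=\rho_0$. Put $H=\kappa\rho_0^2$, with $\kappa$ a small absolute constant. Let $\Diamond$ be the past and future domain of dependence of $\{t_0\}\times[s_0-H,s_0+H]$. In $\Diamond$ we have $|t-t_0|\le2\kappa\rho_0$ and $r=\rho_0(1+O(\kappa))$.

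Label a point of $\Diamond$ by the feet $s',s''$ at time $t_0$ of its $\underline L$- and $L$-curves. By (1.2) and (2.4),
$$p=p(t_0,s')+O(\kappa),\qquad q=q(t_0,s'')+O(\kappa),\qquad dt\,ds=(1+O(\kappa))\frac{ds'ds''}{2\rho_0}.$$
Let $\bar p,\bar q$ be the means of $p,q$ on the base. There $p+q=(r^2)_s$ and $\rho_0^2\le r^2\le\rho_0^2+2H$. Hence $|\bar p+\bar q|\le1$, so $\bar p\bar q\le\frac14$. It follows that $\iint_\Diamond(1-pq)\ge\kappa^2\rho_0^3$.

Tile $[t_1,t_2]$ from the left by intervals $|t-t_0|\le2\kappa\rho(t_0)$, and estimate the last, incomplete interval trivially. This gives, with $C_2$ absolute,
$$\int_{t_1}^{t_2}\rho^2dt\le C_2\int_{t_1}^{t_2}\!\!\int_{r\le2M}(1-pq)\,ds\,dt+C_2\rho(t_2)^3.\tag{6.1}$$

**Step 2: a virial identity.** Let $\delta=1/(6C_2)$. Choose a smooth nonincreasing $\chi(r)$ that equals $1$ for $r\le2M$, vanishes for $r\ge\Lambda M$, and satisfies $|r\chi'|\le\delta$. Here $\Lambda$ is absolute.

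At each time let $s_0$ be a minimum point of $r$, and set $\mathfrak e=1-\operatorname{sgn}(s-s_0)\,rr_s$. Then
$$|r_t|\le\mathfrak e,\qquad 1-pq\le2\mathfrak e,\qquad |\mathfrak e-\partial_s\sigma^\pm|\le2/r\quad\text{for }\pm(s-s_0)>0 .$$
By (2.6), $e_+(s_0)+e_-(s_0)=\mathcal E+2W(\rho)\le\mathcal E+\rho^2$. By (4.2) and its mirror image, the set $\{r\le\Lambda M\}$ then has measure $O(M^2)$. Therefore
$$\int_{r\le\Lambda M}\mathfrak e\,ds\le\rho^2+O(M/\epsilon).\tag{6.2}$$

Let $V=\int r\chi\,r_t\,ds$. By (6.2), $|V|\le2\Lambda M\rho^2$. By (2.3),
$$V'=\int\Big\{\chi\big[\tfrac32(1-pq)-\tfrac12\sin\alpha\sin\beta\big]+r\chi'(1-pq)-(2\chi+r\chi')\Big\}\,ds .$$
The square bracket is at least $1-pq$. Since $(2\chi+r\chi')rr_s=(r^2\chi)_s$, (6.2) also gives
$$\int(2\chi+r\chi')\,ds=\int(2\chi+r\chi')\,\mathfrak e\,ds-2\rho^2\le O(M/\epsilon).$$
So for $M$ large,
$$V'\ge\int_{r\le2M}(1-pq)\,ds-3\delta\rho^2 .$$
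Integrate in time and use (6.1). ∎

**Corollary 6.2.** *There is $c_0>0$ such that $\rho(t)\ge c_0t$ for all large $t$.*

*Proof.* Fix $\epsilon<\frac12$ with $8C_*\epsilon^2<1$. We claim that $\rho(t')\ge\epsilon\rho(t)$ whenever $t'\ge t$ and $\rho(t)$ is large.

If not, let $M=\max_{[0,t']}\rho$. Let $[t_1,t_2]\subset(0,t')$ be the component of $\{\rho\ge\epsilon M\}$ containing a maximum point. Since $\rho$ is 1-Lipschitz, $\int_{t_1}^{t_2}\rho^2\ge M^3/4$. Lemma 6.1 bounds this integral by $2C_*\epsilon^2M^3$, a contradiction.

Let $\tau_j$ be the first time at which $\rho=2^j$. For large $j$ we have $\epsilon2^j\le\rho\le2^{j+1}$ on $[\tau_j,\tau_{j+1}]$. Lemma 6.1 then gives $\tau_{j+1}-\tau_j\le C2^j$, and the corollary follows. ∎

### 6.2. The speed is one

Let $\eta=t-r$. It is nondecreasing along $L$, $\underline L$ and $\partial_t$. So $t-\rho(t)$ is nondecreasing, and it suffices to bound it. Suppose for contradiction that it tends to infinity.

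**Two reference rays.** By (4.3), $\eta$ converges along the forward rays starting far to the right at $t=0$. The convergence is uniform, so the limit depends continuously on the starting point. It tends to $-\infty$ as that point goes to infinity. The same holds on the left.

We can therefore choose a right ray $s_+(t)$ and a left ray $s_-(t)$ with the same limit. Translate time so that this limit is $0$. On both rays $-C/t\le\eta\le0$, so
$$s_+-s_-=t^2+O(\log t).$$
Between the rays $\eta\ge-C$. Outside them $\eta\le C$, by (4.2). Thus for large $t$ the minimum of $r$ is attained between them.

On the right ray, (4.1) gives $\int^tr(1-p)\,dt=O(\log t)$. By Cauchy–Schwarz, $\int^t|\sin\alpha|\,dt=O(\log t)$, and hence $z=O(\log t)$. The left ray is analogous.

**A second virial identity.** Let $\Psi=t^2-r^2+\frac12z^2$. By (2.1),
$$\Box\Psi=3(1+pq)=6\eta_t-3(1-p)(1+q)\le6\eta_t .\tag{6.3}$$
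Define $I=\int_{s_-}^{s_+}\Psi\,ds$ and $J=\int_{s_-}^{s_+}\eta\,ds$. We have
$$\frac d{dt}\int_{s_-}^{s_+}\Psi_t\,ds=\int_{s_-}^{s_+}\Box\Psi\,ds+rL\Psi|_{s_+}+r\underline L\Psi|_{s_-} .$$
Since $L\Psi=2\eta+2r(1-p)+z\sin\alpha$, the time integrals of the boundary terms are $O(t\log^2t)$. On the rays we also have $r\Psi=O(t\log^2t)$ and $r\eta=O(1)$. Integrating (6.3) therefore gives
$$I'\le6J+O(t\log^2t).\tag{6.4}$$

Since $\Psi\ge\eta(t+r)$ and $\eta\ge-C$, we can choose $C_3$ so that
$$\tilde I:=I+C_3t^3\ge t\int_{s_-}^{s_+}(|\eta|+1)\,ds .$$
By Corollary 6.2, the causal future of a minimum point at time $t$ contains an interval of length at least $ct^2$ at time $2t$. On it $\eta\ge t-\rho(t)$. Hence
$$t-\rho(t)\le C\,t^{-3}\tilde I(2t).\tag{6.5}$$
It remains to prove that $\tilde I=O(t^3)$. We do this in two passes.

**First pass.** Let $\nu$ be the image of the measure $t^{-2}ds$ on $[s_-,s_+]$ under $x=r/t$, and let $x_0=\rho/t$. Then $\nu$ has mass $1+O(1/t)$ and is supported in $[x_0,1+C/t]$. On each side of a minimum point, $r$ runs from $\rho$ to at least $t$ with $|rr_s|\le1$. So $\nu\ge2x\,dx$ on $[x_0,1]$, and the remaining mass is $x_0^2+O(1/t)$.

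With $Q(x)=2(1-x)(1-2x)$ we have
$$6tJ-4I=t^4\int Q\,d\nu-2\int_{s_-}^{s_+}z^2\,ds .$$
The function $Q$ is convex, $Q(1)=0$, and $\int_{x_0}^12xQ\,dx=-2x_0^2(1-x_0)^2$. Hence, up to $O(1/t)$,
$$\int Q\,d\nu\le x_0^2\big[\max(Q(x_0),0)-2(1-x_0)^2\big]=-2x_0^2(1-x_0)\min(x_0,1-x_0).$$
For $c_0/2\le x_0\le\frac34$, this is at most a negative constant. For $x_0\ge\frac34$, we use instead that $Q\le-\frac12(1-x^2)$ on $[\frac34,1]$. In both cases, for a fixed $c\in(0,\frac12]$,
$$\int Q\,d\nu\le-c\int(1-x^2)\,d\nu+O(1/t).$$
By (6.4), $tI'\le(4-c)I+O(t^3)$. Hence $\tilde I=O(t^{4-c})$. By (6.5), $|\eta|\le Ct^{1-c}$ between the rays.

**Second pass.** Now
$$2tJ=\int_{s_-}^{s_+}\big(\eta(t+r)+\eta^2\big)\,ds\le I+Ct^{-c}\tilde I .$$
So (6.4) gives $t\tilde I'\le(3+Ct^{-c})\tilde I$, and $\tilde I=O(t^3)$. By (6.5), $t-\rho(t)$ is bounded, a contradiction.

Thus $\rho\to\infty$ implies (E). Together with §2 and Proposition 5.1, this proves **Theorem 1**. ∎

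### 6.3. Proof of Theorem 2

**Lemma 6.3.** *Let $\Gamma$ be a forward ray in $\Omega$ starting at time $t_1$, and suppose $\mathcal E<\inf_\Gamma e$. Then $\rho(t)\neq1$ for $t\ge t_1$, and (C) fails.*

*Proof.* If $\rho(t)=1$, apply (2.6) with $s_+=s_-$ a minimum point. This gives $\mathcal E\ge e(t,s_+)\ge\inf_\Gamma e$, a contradiction.

If (C) holds, take $s_\pm=s(t)\pm\bar s$, where $\bar s>0$ and $r_c(\bar s)=\frac32$. For large $t$ we have $r\ge1$ outside $(s_-,s_+)$, and $\Gamma$ lies to the right of $s_+$. Also $\sigma^+(s_+)-\sigma^-(s_-)\to0$, since this difference vanishes on the catenoid. So (2.6) gives the same contradiction. ∎

If $\mathcal E<0$, the lemma applies to any ray starting far to the right at $t=0$. Theorem 2 now follows from Theorem 1 and the continuity of $\rho$. ∎

## 7. Leaving a neighbourhood of the catenoid

From now on solutions are mirror symmetric. In this section $\partial_t$ is taken at fixed $y$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(r_c\,dy)$.

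### 7.1. Normal graphs

Write $X=X_c(y)-ie^{i\theta_c}\phi$, and put
$$\mathbf w=(w_1,w_2,w_3)=(\phi/r_c^2,\ \phi_t,\ \phi_y),\qquad \tilde\alpha=\alpha-\theta_c(y),\qquad\tilde\beta=\beta-\theta_c(y).$$
Then $r=r_c(1+w_1)$, and (1.1) becomes
$$Ly=\frac{\cos\tilde\alpha}{1-w_1},\qquad L\phi=-\sin\tilde\alpha,\qquad \underline Ly=-\frac{\cos\tilde\beta}{1-w_1},\qquad\underline L\phi=\sin\tilde\beta .\tag{7.1}$$
So $\mathbf w\mapsto(w_1,\tilde\alpha,\tilde\beta)$ is a diffeomorphism near $0$, with
$$\tilde\alpha=-\phi_t-\phi_y+O(|\mathbf w|^2),\qquad \tilde\beta=\phi_t-\phi_y+O(|\mathbf w|^2).$$

The area Lagrangian is $r_c\mathcal L(\mathbf w)$ [DKSW, Appendix A], where
$$\mathcal L=(1+w_1)\sqrt{(1-w_1)^2(1-w_2^2)+w_3^2}=1-w_1^2-\tfrac12w_2^2+\tfrac12w_3^2+O(|\mathbf w|^3).$$
With $\mathcal L_j=\partial\mathcal L/\partial w_j$, the equation of motion is
$$\partial_t(r_c\mathcal L_2)+\partial_y(r_c\mathcal L_3)=r_c^{-1}\mathcal L_1 .\tag{7.2}$$

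Let $\mathcal Q(\psi)=\|\psi_y\|^2-2\|\psi/r_c^2\|^2$. In the variable $x=y/r_c$ it equals $\int_{-1}^1((1-x^2)\psi_x^2-2\psi^2)\,dx$. Legendre polynomials diagonalize this form, with eigenvalues $j(j+1)-2$. On even functions it is therefore nondegenerate of index one. Since $\mathcal Q(\psi,Y)=-k^2\langle\psi,Y\rangle$, we get
$$\mathcal Q(\psi)\asymp\|\psi_y\|^2+\|\psi/r_c^2\|^2\qquad\text{for even }\psi\perp Y.\tag{7.3}$$

The function $r_c^{1/2}Y$ solves a one-dimensional Schrödinger equation with the integrable potential $-(6+y^2)/4r_c^4$. Hence
$$Y\asymp r_c^{-1/2}e^{-k|y|},\qquad Y'/Y\to\mp k\ \text{ as }y\to\pm\infty.\tag{7.4}$$

Define $x_\pm=k\langle\phi,Y\rangle\mp\langle\mathcal L_2,Y\rangle$. Let $\varepsilon$ be small. In Theorem 3 we take $\delta_0=\varepsilon^3$ and $\delta_1=c\varepsilon^3$, with $c$ a small absolute constant. These data have finite energy, and (2.6) at $y=\pm2$ gives $\mathcal E=O(\varepsilon^3)$.

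**Lemma 7.1.** *As long as $|x_+|\le2\varepsilon$, the solution is a classical normal graph. Let $t_1$ be any time in this interval. Put $h=x_+(t_1)/2k$, and let $\mathbf w^0$ correspond to $\phi^0=he^{k(t-t_1)}Y$. Then on $[0,t_1]$,*
$$\|\mathbf w-\mathbf w^0\|+\sup_yr_c^{1/2}|\mathbf w-\mathbf w^0|\le C\varepsilon^{9/8},\qquad|\partial_t\mathbf w|\le C\varepsilon .\tag{7.5}$$

*Proof.* On bounded time intervals, the decay $\mathbf w=O(y^{-2})$ at infinity persists, by Gronwall's inequality along characteristics. So the norms below are continuous in $t$, and the integrations by parts are justified. We make the bootstrap assumption
$$\|\mathbf w\|+\sup r_c^{1/2}|\mathbf w|\le\varepsilon^{3/4}\quad\text{on }[0,t_1],$$
which (7.5) improves.

*The $L^2$ bound.* Testing (7.2) against $Y$ gives
$$\dot x_\pm=\pm kx_\pm+O(\varepsilon^{3/2}).\tag{7.6}$$
Integrate forward for $x_-$ and backward for $x_+$. This gives
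$$x_-=O(\varepsilon^{3/2}),\qquad x_+=2khe^{k(t-t_1)}+O(\varepsilon^{3/2}).$$
In particular $he^{-kt_1}=O(\varepsilon^{3/2})$.

Let $\phi^\perp$ be the part of $\phi$ orthogonal to $Y$. Conservation of $\int(\mathcal L-w_2\mathcal L_2-1)r_c\,dy$ yields
$$\|\phi_t^\perp\|^2+\mathcal Q(\phi^\perp)=x_+x_-+O(\varepsilon^{9/4})=O(\varepsilon^{9/4}).$$
By (7.3), $\|\mathbf w-\mathbf w^0\|\le C\varepsilon^{9/8}$. By Cauchy–Schwarz, this implies $|\phi-\phi^0|\le C\varepsilon^{9/8}r_c^{1/4}$.

*The pointwise bound.* From (1.2) and (7.1),
$$\underline L\tilde\alpha=\frac y{2r_c^2}(\tilde\alpha+\tilde\beta)-\frac{2\phi}{r_c^4}+O(|\mathbf w|^2/r_c).$$
So $Z=r_c^{1/2}\tilde\alpha-\frac12yr_c^{-3/2}\phi$ satisfies
$$\underline LZ=-\tfrac14(6+y^2)r_c^{-7/2}\phi+O(\varepsilon^{3/2}r_c^{-3/2}).$$
The function $Z^0=-(\partial_t+\partial_y)(r_c^{1/2}\phi^0)$ satisfies the same equation with $\phi^0$ in place of $\phi$. Hence $|\underline L(Z-Z^0)|\le C\varepsilon^{9/8}r_c^{-5/4}$.

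Since $|\underline Ly|\ge\frac12$, integration from $t=0$ gives $|Z-Z^0|\le C\varepsilon^{9/8}$. This bounds $r_c^{1/2}(\partial_t+\partial_y)(\phi-\phi^0)$. Evenness gives the same bound for $\partial_t-\partial_y$.

*The derivative bound.* Let $\mathcal K=r^{1/2}(L\alpha+r^{-1}\sin\alpha)$, so that $r^{-1/2}\mathcal K=L\tilde\alpha+O(|\mathbf w|)$. Commuting $L$ through (1.2) gives
$$\underline L\mathcal K=\frac{p-q}r\,\mathcal K+\frac{5(q-p)\sin\alpha+\sin(\alpha-\beta)}{4r^{3/2}} .$$
The coefficient and the source are both $O(\varepsilon r_c^{-3/2})$, and $\mathcal K=O(\varepsilon^3)$ initially. So $\mathcal K=O(\varepsilon)$. Thus $L\tilde\alpha$ and $\underline L\tilde\alpha$ are $O(\varepsilon)$, and the same holds for $\tilde\beta$ by symmetry. This gives $\partial_t\mathbf w=O(\varepsilon)$. ∎

### 7.2. The threshold value

Take two solutions, on a time interval where both satisfy $|x_+|\le2\varepsilon$. Let $\Delta$ denote their difference. Then $\Delta(\nabla\mathcal L)=\mathbf M\,\Delta\mathbf w$, where $\mathbf M$ is the average of the Hessian of $\mathcal L$ along the segment joining them. By (7.5),
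$$\mathbf M=\operatorname{diag}(-2,-1,1)+O(\varepsilon),\qquad\partial_t\mathbf M=O(\varepsilon).$$

By (7.2), $\Delta\phi$ solves the Euler–Lagrange equation of $\frac12r_c\,\Delta\mathbf w\cdot\mathbf M\Delta\mathbf w$. Let
$$\mathcal H=\int\Big(\tfrac12\Delta\mathbf w\cdot\mathbf M\Delta\mathbf w-\Delta w_2\,(\mathbf M\Delta\mathbf w)_2\Big)r_c\,dy$$
be the associated energy. The energy identity, and testing against $Y$, give
$$\dot{\mathcal H}=O(\varepsilon\|\Delta\mathbf w\|^2),\qquad \Delta\dot x_\pm=\pm k\Delta x_\pm+O(\varepsilon\|\Delta\mathbf w\|).$$

Put $\mathcal N=2\mathcal H+\Delta x_+\Delta x_-+(\Delta x_+)^2+(\Delta x_-)^2$. By (7.3), $\mathcal N\asymp\|\Delta\mathbf w\|^2$. Moreover,
$$\dot{\mathcal N}\le2k(\Delta x_+)^2+C\varepsilon\mathcal N,\qquad \frac d{dt}(\Delta x_+)^2\ge2k(\Delta x_+)^2-C\varepsilon\mathcal N .$$
This has two consequences.

* We have $\mathcal N(t)\le e^{Ct}\mathcal N(0)$.
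* The cone $(\Delta x_+)^2\ge\mathcal N/4$ is forward invariant. Inside it, $\Delta x_+$ keeps its sign and grows at least like $e^{kt/2}$.

For the initial difference $(\Delta\lambda\,Y,0)$ we have $(\Delta x_+)^2/\mathcal N=\frac12+O(\varepsilon)$. So, for a suitable absolute $C_4$, the difference starts in the cone with $\Delta x_+\Delta\lambda>0$ whenever
$$|\Delta\lambda|>C_4\|(\Delta\phi_0,\Delta\phi_1)\|_* .\tag{7.7}$$

By (7.6), once $\pm x_+>\varepsilon$, the quantity $\pm x_+$ increases and reaches $2\varepsilon$ in finite time. For fixed $(\phi_0,\phi_1)$, let $I_\pm\subset[-\delta_0,\delta_0]$ be the set of $\lambda$ for which this happens. These sets are disjoint, and they are relatively open by the first consequence. Comparison with the catenoid itself shows that $\pm\delta_0\in I_\pm$.

Hence some $\lambda_*$ lies in neither set. Its solution satisfies $|x_+|\le\varepsilon$ for all time. Two such solutions cannot satisfy (7.7). So $\lambda_*$ is unique and Lipschitz in $(\phi_0,\phi_1)$. By connectedness,
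$$I_-=[-\delta_0,\lambda_*),\qquad I_+=(\lambda_*,\delta_0].$$

For $\lambda=\lambda_*$ the solution is global and classical, with $\rho=1+O(\varepsilon)$. Theorem 1 gives (C). This proves part 2 of Theorem 3.

## 8. After the exit

Let $\lambda\in I_\pm$, and let $t_1$ be the time at which $x_+$ reaches $\pm2\varepsilon$. Then $h=\pm\varepsilon/k$ in Lemma 7.1.

We fix a large absolute number $\tau$, and then take $\varepsilon$ small depending on $\tau$. The constants $c,C,C_1$ below do not depend on $\tau$. Put $h_\tau=|h|e^{-k\tau}$, and let $P$ be the point $t=t_1$, $y=\tau$.

For $y\ge2$ and $t\le t_1$ we have $|f|+|g|\le Cr_c|\mathbf w|$ and $ds\asymp r_c\,dy$. By (7.4) and (7.5),
$$e(P)\le Ch_\tau^2 .\tag{8.1}$$
So $P\in\Omega$, with $E_0=1$. Let $\Gamma$ be the forward ray from $P$.

### 8.1. Pinching for $\lambda<\lambda_*$

Here $h<0$. Suppose $T=\infty$. On the segment $t=t_1$, $\tau\le y\le\tau+1$, we have
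$$g=\tfrac12r_ch(kY-Y')+O(|h|Y/r_c^2)+o(\varepsilon),$$
so $|g|\ge c\sqrt\tau\,h_\tau$. On the other hand, $|\hat g|\le Ch_\tau$ by (8.1) and Proposition 4.1(a). For $\tau$ large, $|g-\hat g|\ge|g|/2$ on the segment.

Apply Proposition 4.1(a) at each point of $\Gamma$, and use (2.4). This gives
$$\inf_\Gamma e\ge2\int_{-\infty}^{u(P)}\mu_\infty^2\,du\ge\int_{t=t_1,\ \tau\le y\le\tau+1}\frac{(g-\hat g)^2}{r^2}\,ds\ge ch_\tau^2 .$$
For small $\varepsilon$ this exceeds $\mathcal E=O(\varepsilon^3)$. Also $\rho(t_1)\le1+hY(0)+o(\varepsilon)<1$.

Lemma 6.3 now excludes both (C) and (E), contradicting Theorem 1. So (P) holds, which is part 1 of Theorem 3.

### 8.2. Smooth expansion for $\lambda>\lambda_*$

Here $h>0$.

**The outer regions.** At $t=0$ we have $f=O(\varepsilon^3)$ in $\Omega$. By (4.3), (4.4), (8.1) and the bound $|\hat f|\le\sqrt e$, we get $|f|\le Ch_\tau$ on $\Gamma$ and to its right. Hence in that region
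$$0<\alpha<\frac1{10},\qquad\Big|\frac1{r\sin\alpha}-1\Big|\le d:=C_1h_\tau .\tag{8.2}$$
The equation for $L\beta$ then preserves $|\beta|\le\frac15$. So the solution is classical there, and also in the mirror region.

**An invariant region.** Let $\mathcal D$ be the part of $\{t\ge t_1\}$ between $\Gamma$ and its mirror image. On its base, $\beta-\alpha=2khY+o(\varepsilon)$, so
$$0<\alpha<\beta<\pi .\tag{8.3}$$
Set $\mathsf A=\log\cot\frac\alpha2$, $\mathsf B=\log\cot\frac\beta2$ and $\kappa=1-2d$. Note that $\cosh\mathsf A=1/\sin\alpha$, and that $\mathsf A=\mathsf B=z$ on the catenoid.

We claim that, on any time interval starting at $t_1$ on which (8.3) holds in $\mathcal D$,
$$\text{(i)}\ \cosh\mathsf A\le(1+d)r,\qquad\text{(ii)}\ \mathsf A\ge\kappa z+d,\qquad\text{(iii)}\ \cosh(\kappa z)\le(1-8d)r .$$
By mirror symmetry, (i) and (ii) also give $\cosh\mathsf B\le(1+d)r$ and $\mathsf B\le\kappa z-d$.

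*On the base.* For $|y|\le\tau$, Lemma 7.1 gives, with errors $o(\varepsilon)$,
$$r\sin\alpha-1=hP_1,\qquad\mathsf A-z=hP_2,\qquad\log\frac r{\cosh z}=hY,$$
where
$$P_1=r_c^{-2}Y-y(Y'+kY),\qquad P_2=(r_cY)'+kr_cY .$$
The equation for $Y$ implies
$$(k-\partial_y)P_1=k(1+r_c^{-2})Y,\qquad(k-\partial_y)P_2=\frac{P_1(y)+P_1(-y)}{2r_c}.$$
Integrating from $+\infty$ shows that $P_1>0$, and then that $P_2>0$. In particular (i) holds.

Conditions (ii) and (iii) follow, for small $\varepsilon$, from
$$P_2>C_1e^{-k\tau}(1-2z_c),\qquad Y>C_1e^{-k\tau}(9-2z_c\tanh z_c)\qquad(|y|\le\tau).$$
Both hold for large $\tau$. The second is nontrivial only for $y$ in a fixed compact set. For the first, use that $P_2\asymp r_c^{1/2}e^{-k|y|}$ as $y\to-\infty$, by (7.4), while $|z_c|$ grows only logarithmically.

*On $\Gamma$.* Condition (i) is part of (8.2). Write $r=\cosh\zeta$ with $\zeta>0$. From $\cosh\mathsf A\ge(1-d)r$ and $r\ge R$ we get $\sinh\mathsf A\ge\kappa\sinh\zeta$ and $\mathsf A\ge\zeta-2d$. Hence
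$$L(\zeta-\kappa z)=\sin\alpha\Big(\frac{\sinh\mathsf A}{\sinh\zeta}-\kappa\Big)\ge0 .$$
At $P$ we have $\zeta>z\ge10$. So $\zeta-\kappa z\ge20d$ on all of $\Gamma$. This gives (ii) and (iii) there.

*Inside $\mathcal D$.* By (8.3), $z_s>0$. The time slices of $\mathcal D$ are therefore graphs $r=\mathcal R(t,z)$, over $z$-intervals that grow with $t$. From (1.1),
$$\partial_t\mathcal R=\tanh\frac{\mathsf A-\mathsf B}2>0 .$$
So (iii) propagates from the boundary.

Every backward $\underline L$-curve in $\mathcal D$ reaches the base or $\Gamma$. By (8.3),
$$\underline L(r\sin\alpha)=\tfrac12\big[\sin\alpha\,(\cos\alpha-\cos\beta)+\sin(\beta-\alpha)\big]>0,$$
so (i) propagates. Finally,
$$\underline L(\mathsf A-\kappa z)=\sin\beta\Big(\kappa-\frac{\cosh\mathsf A+\cosh\mathsf B}{2r}\Big).$$
At a point where $\mathsf A=\kappa z+d$, conditions (i) and (iii) give
$$\cosh\mathsf A+\cosh\mathsf B\le\big(e^d(1-8d)+1+d\big)r<2\kappa r .$$
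So the derivative is positive at such a point, and (ii) propagates. The claim is proved.

**Conclusion.** The claim gives $\mathsf A-\mathsf B\ge2d$ and $r\ge1/(1-8d)$ in $\mathcal D$. It also keeps $\alpha$ and $\beta$ away from $0$ and $\pi$ on bounded time intervals. By continuity, (8.3) never fails and $T=\infty$.

The solution is therefore classical everywhere. Since $\rho\ge1/(1-8d)>1$ for $t\ge t_1$, Theorem 1 gives (E). This completes the proof of **Theorem 3**. ∎
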